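\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{simple zeros of Epstein zeta-functions of irrational forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E45, 11M41, 11F66}
\keywords{simple zeros; critical line; Epstein zeta-function; cusp form.}

\begin{abstract}
We prove that the Epstein zeta-function of every irrational positive definite binary quadratic form has infinitely many simple zeros on the critical line. Under a mild Diophantine condition there are $\gg T^{17/25}$ of them between heights $T$ and $2T$. For the Dirichlet series of a symmetric cusp form of any real weight, on any Fuchsian group of finite covolume, we obtain $\gg T^{1-\epsilon}$ such zeros, and a positive proportion when the cusp parameter is an algebraic irrational. All results are unconditional.
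\end{abstract}
\maketitle

\section{Introduction}

Let $Q(x)=x_1^2+\alpha x_1x_2+\beta x_2^2$ be a positive definite quadratic form with real coefficients, and write $s=\sigma+it$. The Epstein zeta-function of $Q$ is
\begin{align}
\zeta_Q(s)=\sum_{x\in\ZZ^2\setminus\{0\}}Q(x)^{-s},\qquad \sigma>1.\notag
\end{align}
Normalizing the first coefficient does not affect the zeros. The function
\begin{align}
\label{epstein}
\Big(\frac{\sqrt{4\beta-\alpha^2}}{2\pi}\Big)^s\Gamma(s)\zeta_Q(s)
\end{align}
continues to the plane and is invariant under $s\mapsto1-s$. For a Dirichlet series $\varphi$ with a functional equation of this shape we put
\begin{align}
N_s(T,\varphi)=\big|\{\gamma:\ T<\gamma\le2T,\ \varphi(\tfrac12+i\gamma)=0,\ \varphi'(\tfrac12+i\gamma)\neq0\}\big|.\notag
\end{align}
The number of all zeros in this range of heights has order $T\log T$.

The study of zeros of $\zeta_Q$ on the critical line goes back to Potter and Titchmarsh \cite{PT} in 1935 and Kober \cite{Kob} in 1936. Hecke \cite{Hec} took up the same question for the Dirichlet series of automorphic forms in 1937; see also Berndt \cite{Ber}. For integral $Q$, Rezvyakova \cite{Rez} proved that a positive proportion of the zeros lie on the line. These arguments detect changes of sign, so they do not distinguish a simple zero from a triple zero.

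The known ways of finding simple zeros rest on Euler products. For the Riemann zeta-function, Levinson's method gives a positive proportion (see \cite{HB}), and Alp\"oge and Furman \cite{AF} recently obtained more than two thirds. In degree two, infinitely many simple zeros were found by Conrey, Ghosh and Gonek \cite{CGG} for zeta-functions of quadratic fields, by Conrey and Ghosh \cite{CG1} for Ramanujan's series, and by Booker \cite{Boo} for holomorphic newforms; de Faveri \cite{dF} gave a power lower bound in the last case. When $Q$ is integral, $\zeta_Q$ is a linear combination of Euler products. Bombieri and Hejhal \cite{BH} showed that almost all zeros of such combinations are simple and on the line, assuming the Generalized Riemann Hypothesis and a spacing hypothesis.

We call $Q$ \emph{irrational} if $\alpha$ and $\beta$ are not both rational. All but countably many forms are irrational, and no Euler product is available for them. As far as we know, it has been open whether $\zeta_Q$ must then have infinitely many simple zeros on the critical line. We show that it must.

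Let $\|\cdot\|$ be the distance to the nearest integer. We call $Q$ \emph{Diophantine} if there is a $B$ such that $\max(\|q\alpha\|,\|q\beta\|)\ge q^{-B}$ for all integers $q\ge2$. Every irrational form with algebraic coefficients is Diophantine.

\begin{theorem}
\label{thm1}
Let $Q$ be irrational. Then $\zeta_Q$ has infinitely many simple zeros on the critical line. More precisely,
\begin{align}
\label{main1}
N_s(T,\zeta_Q)\gg_Q T^{17/25}(\log T)^2
\end{align}
for an unbounded set of $T$. If $Q$ is Diophantine, then \eqref{main1} holds for all large $T$.
\end{theorem}

The method also applies in Hecke's setting. Let $k>0$ be real, let $0<\kappa\le1$, and let
\begin{align}
f(z)=\sum_{n\ge0}b_ne^{2\pi i(n+\kappa)z}\notag
\end{align}
be a non-zero holomorphic function on the upper half-plane $\HH$. We call $f$ a \emph{symmetric cusp form} of weight $k$ if the following two conditions hold.
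\begin{itemize}
\item[(a)] $(\operatorname{Im}z)^{k/2}|f(z)|$ is bounded, and is invariant under a Fuchsian group of finite covolume that contains $z\mapsto z+1$.
\item[(b)] There are $H>0$ and $\varepsilon_f$ of modulus one such that $f(i/(Hy))=\varepsilon_fy^k\overline{f(iy/H)}$ for $y>0$.
\end{itemize}
We put $L(s,f)=\sum_{n\ge0}b_n(n+\kappa)^{-s-(k-1)/2}$.

\begin{theorem}
\label{thm2}
Let $f$ be a symmetric cusp form and let $\epsilon>0$. Then $N_s(T,L(\cdot,f))\gg_{f,\epsilon}T^{1-\epsilon}$ for all large $T$. If $\kappa$ is irrational, then
\begin{align}
\label{main2}
N_s(T,L(\cdot,f))\gg_fT\log T
\end{align}
for an unbounded set of $T$. If $\kappa$ is an algebraic irrational, then \eqref{main2} holds for all large $T$.
\end{theorem}

The point of Theorem \ref{thm2} is that nothing arithmetic is assumed. It covers all cusp forms with real coefficients on Hecke's triangle groups. It also covers the powers $\eta^r$, $r>0$, of the Dedekind eta-function, for which $\kappa\equiv r/24\pmod 1$; the Dirichlet series of powers of $\eta$ were considered in \cite{CG2}. For example, a positive proportion of the zeros of $L(s,\eta^{\sqrt2})$ are simple and lie on the critical line.

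Two ideas in the proof come from earlier work. Detecting sign changes of the Hardy function $Z$ through the mean of $Z(t)Z(t+h)$ is due to Atkinson \cite{Atk}, and was developed by Baluyot \cite{Bal}. Comparing an inequality of Wirtinger's type with mean values of $Z$ and its derivatives is Hall's method \cite{Hal} for large gaps between zeros. Our main new ingredient is Lemma \ref{lemkey}, which limits how much triple zeros can contribute to Atkinson's mean. The deepest result that we quote is the theorem of Eskin, Margulis and Mozes \cite{EMM} on the spacing of the values of $Q$.

\section{sketch of the proof}
\label{sec2}

We treat both theorems together. Let $\varphi(s)=\sum a_n\lambda_n^{-s}$, where $0<\lambda_1\le\lambda_2\le\cdots\to\infty$ and
\begin{align}
\label{abs}
\sum_{\lambda_n\le X}|a_n|\ll X.
\end{align}
Suppose that, for some $A>0$ and $\mu>-1/2$, the function $\Lambda(s)=A^s\Gamma(s+\mu)\varphi(s)$ continues to the plane with at most simple poles at $0$ and $1$, is bounded at infinity in vertical strips, and satisfies
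\begin{align}
\label{fe}
\Lambda(s)=\overline{\Lambda(1-\bar s)}.
\end{align}
By the Phragm\'en--Lindel\"of principle, $\varphi$ has polynomial growth in vertical strips, and $\varphi(s)\ll|t|^{1-\sigma+\epsilon}$ for $0\le\sigma\le1$, $|t|\ge1$. Write \eqref{fe} as $\varphi(s)=\chi(s)\bar\varphi(1-s)$, where $\bar\varphi(s)=\overline{\varphi(\bar s)}$. Define a real analytic function $\vartheta$ by $\chi(\frac12+it)=e^{-2i\vartheta(t)}$. Then
\begin{align}
Z(t)=e^{i\vartheta(t)}\varphi(\tfrac12+it)\notag
\end{align}
is real for real $t$, and $N_s(T,\varphi)$ counts its simple zeros in $(T,2T]$. Throughout, $\LL=\log T$, and implied constants may depend on $\varphi$.

Here is an outline. For $t$ of size $T$, the function $x\mapsto Z(t+x/\LL)$ is a superposition of waves with frequencies in $[-1,1]$. If the $\lambda_n$ do not cluster, then on average over $t$ its energy is spread evenly over these frequencies. A real function without simple zeros can change sign only where it vanishes to order at least three, and we show that such a function cannot have its energy spread evenly. The obstruction comes from the frequencies of absolute value at least $17/25$, which correspond to the terms with $\lambda_n\le T^{8/25}$.

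We now state the hypothesis on clustering. Given numbers $\ell_n>0$, put
\begin{align}
R(X)=\sum_{\ell_m=\ell_n\le X}a_m\bar a_n,\qquad
P(X,\delta)=\sum_{\substack{\ell_m,\ell_n\le X\\0<|\ell_m-\ell_n|\le\delta}}|a_ma_n|.\notag
\end{align}
The function $R$ is non-negative and non-decreasing. We call an unbounded set $\mathcal T$ of heights \emph{regular} if for each $T\in\mathcal T$ there are numbers $\ell_n=\lambda_n(1+O(T^{-3}))$ and $c_T\gg1$ such that the following hold as $T\to\infty$ in $\mathcal T$, for each fixed $\epsilon>0$.
\begin{itemize}
\item[(R1)] $R(X)\ll c_TX$ for $X\le T^2$, and $R(X)\sim c_TX$ uniformly for $T^\epsilon\le X\le T^2$.
\item[(R2)] $P(X,T^{-\epsilon})=o(X)$ uniformly for $X\le T^2$.
\item[(R3)] For $T^{1/2}\le X\le T^2$, the sum of $|a_ma_n|$ over $\ell_m,\ell_n\le X$ with $|\ell_m-\ell_n|\le1$ is $O(c_TX)$.
\end{itemize}
We shall take $\ell_n=\lambda_n$, except when $Q$ is not Diophantine. Put
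\begin{align}
S(t)=\sum_{1<\ell_n\le T^{8/25}}a_n\ell_n^{-1/2-it}.\notag
\end{align}

\begin{proposition}
\label{prop}
Let $\mathcal T$ be regular. There is a constant $K$ with the following property. Let $\mathcal E$ be the union of the intervals $[\gamma-2K/\LL,\gamma+2K/\LL]$ over the ordinates $\gamma$ counted by $N_s(T,\varphi)$. Then, for all large $T\in\mathcal T$,
\begin{align}
\label{mass}
\int_{\mathcal E}|S(t)|^2dt\gg T\LL.
\end{align}
\end{proposition}

Since
\begin{align}
\label{count}
N_s(T,\varphi)\ge\frac{\LL}{4K}|\mathcal E|,
\end{align}
an upper bound for $S$, or for its fourth moment, then gives a lower bound for $N_s(T,\varphi)$.

Section \ref{sec3} supplies the mean values and section \ref{sec4} the inequality for functions without simple zeros. Proposition \ref{prop} is proved in section \ref{sec5}. In section \ref{sec6} we find a regular set for every irrational form.

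\section{mean value results}
\label{sec3}

In sections \ref{sec3} and \ref{sec5}, $T$ tends to infinity in a regular set. Fix a smooth $\Phi\ge0$ with compact support in $(1,2)$ and integral $1$, and write
\begin{align}
\langle\psi\rangle=\frac1{c_TT\LL}\int\Phi(t/T)\psi(t)dt.\notag
\end{align}

\begin{lemma}
\label{lemmean}
Fix $B\ge1$. Uniformly for functions $b$ supported in $(0,BT]$ with $|b|\le1$,
\begin{align}
\Big\langle\Big|\sum_na_nb(\ell_n)\ell_n^{-1/2-it}\Big|^2\Big\rangle=\frac1{c_T\LL}\int|b(X)|^2\frac{dR(X)}X+o(1).\notag
\end{align}
\end{lemma}

\begin{proof}
The pairs with $\ell_m=\ell_n$ give the main term. For every $j$, the other pairs contribute
\begin{align}
\label{off}
\ll_j\frac1{c_T\LL}\sum_{\substack{\ell_m,\ell_n\le BT\\\ell_m\neq\ell_n}}\frac{|a_ma_n|}{(\ell_m\ell_n)^{1/2}}\Big(1+T\Big|\log\frac{\ell_m}{\ell_n}\Big|\Big)^{-j}.
\end{align}
Fix $0<\epsilon<1/6$. By \eqref{abs}, with $j$ large, the pairs with $|\log(\ell_m/\ell_n)|>T^{\epsilon-1}$ contribute $o(1)$. For the remaining pairs we take $j=2$, and we divide them into $O(\LL)$ groups $X<\ell_m\le2X$, where $X$ is a power of $2$. In such a group $X/2\le\ell_n\le3X$.

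If $X\le T^{1-3\epsilon}$, then $|\ell_m-\ell_n|\le T^{-\epsilon}$. By (R2), the group adds $O(P(3X,T^{-\epsilon})/X)=o(1)$ to the sum in \eqref{off}.

There are $O(\epsilon\LL)$ other groups. For one of these, let $A_u$ be the sum of $|a_n|$ over $u\le\ell_n<u+1$, $\ell_n\le3X$. Since $X\ll T$, we have $T|\log(\ell_m/\ell_n)|\gg|\ell_m-\ell_n|$. By (R3), the group adds
\begin{align}
\ll\frac1X\sum_{u,v\in\ZZ}\frac{A_uA_v}{(1+|u-v|)^2}\ll\frac1X\sum_{u\in\ZZ}A_u^2\ll c_T.\notag
\end{align}
The total is $O(\epsilon)+o(1)$, and $\epsilon$ is arbitrary.
\end{proof}

For a function $g$ of bounded variation on $[0,1]$, let $\|g\|_*$ be the sum of its supremum norm and its total variation, and put
\begin{align}
D(t;g)=\sum_{1<\ell_n\le T}a_ng(\omega_n)\ell_n^{-1/2-it},\qquad\omega_n=1-\frac{\log\ell_n}{\LL}.\notag
\end{align}
By (R1) and partial summation, $(c_T\LL)^{-1}\int_{(1,T^v]}dR(X)/X=v+o(1)$ uniformly for $0\le v\le1$. A second partial summation and Lemma \ref{lemmean} give, uniformly in $g$,
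\begin{align}
\label{flat}
\langle|D(t;g)|^2\rangle=\int_0^1|g(\omega)|^2d\omega+o(\|g\|_*^2).
\end{align}

\begin{lemma}
\label{lemafe}
Fix $K\ge1$ and put $e_x(\omega)=e^{i\omega x}$. For real $|x|\le K$ define $E_t(x)$ by
\begin{align}
Z(t+x/\LL)=2\operatorname{Re}\big(e^{i\vartheta(t)}D(t;e_x)\big)+E_t(x).\notag
\end{align}
Then $\langle|E_t^{(j)}(x)|^2\rangle=o(1)$ for $0\le j\le3$, uniformly in $x$.
\end{lemma}

\begin{proof}
Choose a smooth real function $\rho$ with $\rho(u)=0$ for $u\le-1$ and $\rho(u)+\rho(-u)=1$. The function $V(w)=\int\rho'(u)e^{-wu}du$ is entire and even, decays rapidly in vertical strips, and has $V(0)=1$.

Let $T\le t\le2T$ and $Y=At$. Allow $x$ to be complex with $|x|\le K+1$, and put $s=\frac12+it+ix/\LL$. Then
\begin{align}
\sum_na_n\lambda_n^{-s}\rho\Big(\log\frac Y{\lambda_n}\Big)=\frac1{2\pi i}\int_{(2)}\varphi(s+w)Y^wV(w)\frac{dw}w.\notag
\end{align}
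Move the contour to $\operatorname{Re}w=-1/4$, apply the functional equation, and replace $w$ by $-w$. A pole of $\varphi$ makes a negligible contribution because $V$ decays. The right side becomes
\begin{align}
\varphi(s)-\frac1{2\pi i}\int_{(1/4)}\chi(s-w)\bar\varphi(1-s+w)Y^{-w}V(w)\frac{dw}w+O(T^{-1}).\notag
\end{align}
The range $|w|>T^{1/4}$ is negligible. In the remaining range $\bar\varphi(1-s+w)\ll T^{1/4+\epsilon}$, and Stirling's formula gives
\begin{align}
\chi(s-w)=\chi(s)Y^{2w}\big(1+O((1+|w|^2)/T)\big),\qquad|\chi(s)|\asymp1.\notag
\end{align}
So we may replace $\chi(s-w)$ by $\chi(s)Y^{2w}$ at a cost of $O(T^{-1/3})$, and then return to $\operatorname{Re}w=2$. Both resulting sums are $O(T^{1/2})$ by \eqref{abs}. We multiply by
\begin{align}
e^{i\vartheta(t+x/\LL)}=e^{i\vartheta(t)}Y^{ix/\LL}(1+O(1/T))\notag
\end{align}
and replace $\lambda_n$ by $\ell_n$, which costs $O(T^{-3/2})$. This gives
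\begin{align}
\label{afe}
Z(t+x/\LL)=e^{i\vartheta(t)}\Sigma_t(x)+e^{-i\vartheta(t)}\overline{\Sigma_t(\bar x)}+O(T^{-1/3}),
\end{align}
where
\begin{align}
\Sigma_t(x)=Y^{ix/\LL}\sum_na_n\ell_n^{-1/2-it-ix/\LL}\rho\Big(\log\frac{At}{\ell_n}\Big).\notag
\end{align}

The terms with $\ell_n\le1$ are $O(1)$. Next write
\begin{align}
\rho\Big(\log\frac{At}\ell\Big)=\mathbf 1_{\ell\le T}+\Big\{\rho\Big(\log\frac{AT}\ell\Big)-\mathbf 1_{\ell\le T}\Big\}+\int_T^t\rho'\Big(\log\frac{A\tau}\ell\Big)\frac{d\tau}\tau.\notag
\end{align}
The expression in braces and the function $\rho'(\log(A\tau/\ell))$ are bounded, do not depend on $t$, and are supported in $T/B\le\ell\le BT$ for a constant $B$. By Lemma \ref{lemmean} and (R1), the corresponding sums over $n$ have mean square $o(1)$, uniformly in $\tau$. We bound the integral by the integral of the absolute value over $T\le\tau\le2T$ and use Minkowski's inequality. Since $Y^{ix/\LL}=e^{ix}(1+O(1/\LL))$, it follows with \eqref{flat} that
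\begin{align}
\langle|\Sigma_t(x)-D(t;e_x)|^2\rangle=o(1).\notag
\end{align}
By \eqref{afe}, the holomorphic continuation of $E_t$ therefore satisfies $\langle|E_t(x)|^2\rangle=o(1)$ uniformly for complex $|x|\le K+1$. Cauchy's formula on circles of radius $1$ gives the same for the derivatives.
\end{proof}

\section{functions without simple zeros}
\label{sec4}

We write $\widehat F(\xi)=\int F(x)e^{-i\xi x}dx$, and we put
\begin{align}
p(\xi)=\frac{23}{10}\,\xi^2\Big(\xi^2-\frac{25}{36}\Big)^2.\notag
\end{align}

\begin{lemma}
\label{lemkey}
Let $W\ge0$ be smooth and supported in $[-K,K]$. Let $g$ be a real-valued analytic function on $[-K,K]$ with no simple zero there, and put $F=Wg$. Then
\begin{align}
\int\big(\cos4\xi+p(\xi)\big)|\widehat F(\xi)|^2d\xi\ge0.\notag
\end{align}
\end{lemma}

\begin{proof}
Let $\nu=5/6$ and $F^\sharp=F'''+\nu^2F'$. Put
\begin{align}
G(x)=\frac{1-\cos\nu x}{\nu^2},\qquad I(a)=\int_0^aG(x)^2dx.\notag
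\end{align}
We claim that for every real $y$
\begin{align}
\label{local}
F(y)F(y+4)+\frac{I(2)}2\int_y^{y+4}F^\sharp(u)^2du\ge0.
\end{align}

We may suppose that $F(y)F(y+4)<0$. Then $g$ has a zero $c\in(y,y+4)$ of odd order. This order is at least three, so $F(c)=F'(c)=F''(c)=0$. We have $G'''+\nu^2G'=0$, $G(0)=G'(0)=0$ and $G''(0)=1$. Hence
\begin{align}
F(x)=\int_c^xG(x-u)F^\sharp(u)du.\notag
\end{align}
With $a=c-y$, Cauchy's inequality gives
\begin{align}
|F(y)F(y+4)|&\le\Big(I(a)\int_y^c(F^\sharp)^2\Big)^{1/2}\Big(I(4-a)\int_c^{y+4}(F^\sharp)^2\Big)^{1/2}\notag\\
&\le\frac12\big(I(a)I(4-a)\big)^{1/2}\int_y^{y+4}(F^\sharp)^2.\notag
\end{align}
The function $G(x)=2\nu^{-2}\sin^2(\nu x/2)$ is log-concave on $(0,4]$. Therefore
\begin{align}
\frac{I(a)}{I'(a)}=\int_0^a\frac{G(a-u)^2}{G(a)^2}du\notag
\end{align}
increases with $a$, which means that $I$ is log-concave. So $I(a)I(4-a)\le I(2)^2$, and \eqref{local} follows.

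Integrating \eqref{local} over $y$ and applying Plancherel's theorem, we get
\begin{align}
\int\big(\cos4\xi+2I(2)\,\xi^2(\xi^2-\nu^2)^2\big)|\widehat F(\xi)|^2d\xi\ge0.\notag
\end{align}
Finally,
\begin{align}
I(2)=\frac{1296}{625}\Big(3-\frac{12}5\sin\frac53+\frac3{10}\sin\frac{10}3\Big)=1.1484\ldots,\notag
\end{align}
so $2I(2)<23/10$.
\end{proof}

We need a weight that is negative only at high frequencies. Define
\begin{align}
h(\xi)=\begin{cases}\max(\cos4\xi,0)+p(\xi),&|\xi|\le0.43,\\0,&0.43<|\xi|<0.68,\\\cos4\xi+p(\xi),&|\xi|\ge0.68.\end{cases}\notag
\end{align}

\begin{lemma}
\label{lemh}
For all $\xi$ we have $h(\xi)\ge\cos4\xi+p(\xi)$ and $h(\xi)\ge-\mathbf 1_{|\xi|\ge0.68}$. Moreover $\int_0^1h(\xi)d\xi<-0.006$.
\end{lemma}

\begin{proof}
For $0.43\le\xi\le0.68$ we have $\cos4\xi\le\cos1.72<-0.148$, while
\begin{align}
p(\xi)\le\frac{23}{10}\cdot\frac4{27}\Big(\frac56\Big)^6<0.115.\notag
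\end{align}
This proves the first inequality, and the second is clear.

A primitive of $\xi^2(\xi^2-25/36)^2$ is $\Psi(\xi)=\xi^7/7-5\xi^5/18+625\xi^3/3888$. To six decimal places,
\begin{align}
\Psi(0.43)=0.009086,\qquad\Psi(0.68)=0.019762,\qquad\Psi(1)=0.025830,\notag
\end{align}
and $\sin4=-0.756802$, $\sin2.72=0.409214$. Since $\pi/8<0.43$,
\begin{align}
\int_0^1h(\xi)d\xi&=\frac{1+\sin4-\sin2.72}4+\frac{23}{10}\big(\Psi(0.43)+\Psi(1)-\Psi(0.68)\big)\notag\\
&<-0.0415+0.0349<-0.006.\notag\qedhere
\end{align}
\end{proof}

\section{lower bound for the mean square near simple zeros}
\label{sec5}

We now prove Proposition \ref{prop}. Fix an even smooth $W_0\ge0$, supported in $[-1,1]$, with $2\pi\int W_0^2=1$. Put
\begin{align}
W(x)=K^{-1/2}W_0(x/K),\qquad F_t(x)=W(x)Z(t+x/\LL).\notag
\end{align}
We write $o_K(1)$ for a quantity whose absolute value has an upper limit, as $T\to\infty$, that tends to $0$ as $K\to\infty$.

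By Lemma \ref{lemafe},
\begin{align}
\label{expand}
\widehat F_t(\xi)=U_t(\xi)+\overline{U_t(-\xi)}+\widehat{WE_t}(\xi),\qquad U_t(\xi)=e^{i\vartheta(t)}D\big(t;\widehat W(\xi-\cdot)\big),
\end{align}
and by the same lemma and Plancherel's theorem,
\begin{align}
\label{err}
\int\langle|\widehat{WE_t}(\xi)|^2\rangle(1+\xi^6)d\xi=o(1).
\end{align}
Since $\|\widehat W(\xi-\cdot)\|_*\ll_K(1+|\xi|)^{-5}$, formula \eqref{flat} gives
\begin{align}
\label{U}
\langle|U_t(\xi)|^2\rangle=m(\xi)^2+o\big((1+|\xi|)^{-10}\big),\qquad m(\xi)=\Big(\int_0^1\widehat W(\xi-\omega)^2d\omega\Big)^{1/2}.
\end{align}

The function $\widehat W(\xi)^2=K\widehat W_0(K\xi)^2$ is a rapidly decreasing approximate identity. So, as $K\to\infty$, $m^2\to\mathbf 1_{[0,1]}$ in $L^1$ of the measure $(1+\xi^6)d\xi$. It follows that $m\to\mathbf 1_{[0,1]}$ in $L^2$ of that measure, and in particular
\begin{align}
\int m(\xi)m(-\xi)(1+\xi^6)d\xi\to0.\notag
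\end{align}
This controls the cross term between $U_t(\xi)$ and $\overline{U_t(-\xi)}$. As $h$ is even and $h(\xi)\ll1+\xi^6$, we deduce from \eqref{expand}--\eqref{U} and Lemma \ref{lemh} that
\begin{align}
\label{neg}
\Big\langle\int h(\xi)|\widehat F_t(\xi)|^2d\xi\Big\rangle=2\int_0^1h(\xi)d\xi+o_K(1)\le-0.012+o_K(1).
\end{align}

Let $\mathcal B$ be the set of $t$ for which $Z$ has a simple zero in $[t-K/\LL,t+K/\LL]$. For $t\notin\mathcal B$, the inner integral on the left of \eqref{neg} is non-negative by Lemmas \ref{lemkey} and \ref{lemh}. For $t\in\mathcal B$ it is at least $-2\int_{0.68}^\infty|\widehat F_t(\xi)|^2d\xi$, because $F_t$ is real. Hence
\begin{align}
\label{bad}
\Big\langle\mathbf 1_{\mathcal B}(t)\int_{0.68}^\infty|\widehat F_t(\xi)|^2d\xi\Big\rangle\ge0.006+o_K(1).
\end{align}

Let $U_t^*(\xi)$ be the part of $U_t(\xi)$ with $\omega_n\ge0.68$, that is, with $\ell_n\le T^{8/25}$. By \eqref{flat}, \eqref{expand} and \eqref{err},
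\begin{align}
\int_{0.68}^\infty\langle|\widehat F_t(\xi)-U_t^*(\xi)|^2\rangle d\xi\le3\int_{0.68}^\infty\int_{-1}^{0.68}\widehat W(\xi-\omega)^2d\omega\,d\xi+o(1)=o_K(1).\notag
\end{align}
Combining this with \eqref{bad}, we can fix $K$ so that for all large $T\in\mathcal T$
\begin{align}
\Big\langle\mathbf 1_{\mathcal B}(t)\int_{\RR}|U_t^*(\xi)|^2d\xi\Big\rangle\ge0.005.\notag
\end{align}

Now $U_t^*$ is the Fourier transform of $e^{i\vartheta(t)+ix}W(x)S(t+x/\LL)$. Therefore
\begin{align}
2\pi\int W(x)^2\int_{\mathcal B}\Phi(t/T)|S(t+x/\LL)|^2dt\,dx\ge0.005\,c_TT\LL.\notag
\end{align}
If $t\in\mathcal B$, $\Phi(t/T)\neq0$ and $|x|\le K$, then $t+x/\LL\in\mathcal E$. Since $2\pi\int W^2=1$ and $c_T\gg1$, this proves \eqref{mass}. \qed

\section{spacing of the values of $Q$}
\label{sec6}

For $\varphi=\zeta_Q$ the terms are indexed by $x\in\ZZ^2\setminus\{0\}$, with $a_x=1$ and $\lambda_x=Q(x)$. The assumptions \eqref{abs} and \eqref{fe} hold with $\mu=0$, by \eqref{epstein}. In this section we always write $u=x+y$ and $v=x-y$.

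\begin{lemma}
\label{lemdio}
If $Q$ is Diophantine, the set of all large $T$ is regular for $\zeta_Q$.
\end{lemma}

\begin{proof}
Take $\ell_x=Q(x)$. We first count exact coincidences. Write $Q=\sum\theta_jQ_j$, where the $\theta_j$ are a basis of the rational span of $1,\alpha,\beta$. The forms $Q_j$ are rational and linearly independent, and there are at least two of them. Let $M_j$ be their matrices. For integral $x,y$, we have $Q(x)=Q(y)$ if and only if $v^tM_ju=0$ for all $j$.

If $v\neq0$, this forces $\det(M_1u,M_2u)=0$. This determinant is a constant multiple of the Jacobian of $Q_1$ and $Q_2$, which is a non-zero quadratic form in $u$ because $Q_1/Q_2$ is not constant. So a non-zero $u$ lies on one of at most two lines, and this line determines the line of $v$. The integral solutions of $Q(x)=Q(y)$ are therefore the integral points of at most four rational planes, two of which are $x=\pm y$. Hence $R(X)\sim cX$ for some $c>0$. This gives (R1) with $c_T=c$.

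For near coincidences we use \cite[Theorem 1.3]{EMM}. It applies to an irrational form of signature $(2,2)$, unless for every $N$ the form lies within $r^{-N}$ of $Q'/r$ for some real $r\ge2$ and some split integral form $Q'$. For $Q(x)-Q(y)$, such an approximation with $N$ large would give an integer $q\ge2$ with $q\asymp r$ and $\|q\alpha\|,\|q\beta\|\ll r^{1-N}$. This is impossible as $Q$ is Diophantine. The theorem then shows that, for a constant $C=C(Q)$ and each fixed $\delta>0$,
\begin{align}
\big|\{(x,y):Q(x),Q(y)<X,\ 0<|Q(x)-Q(y)|<\delta\}\big|\sim C\delta X\qquad(X\to\infty).\notag
\end{align}
Taking $\delta=2$ gives (R3). For fixed small $\delta$ and large $T$, we get $P(X,T^{-\epsilon})\le2C\delta X$ when $X\ge X_0(\delta)$, and $P(X,T^{-\epsilon})=0$ when $X<X_0(\delta)$. This gives (R2).
\end{proof}

For the other forms we choose heights at which $Q$ can be replaced by a rational form with large denominator.

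\begin{lemma}
\label{lemliou}
If $Q$ is irrational and not Diophantine, there is a regular set for $\zeta_Q$.
\end{lemma}

\begin{proof}
There is a sequence of integer triples $(q,r_1,r_2)$, each with greatest common divisor $1$, such that
\begin{align}
|\alpha-r_1/q|,\ |\beta-r_2/q|\le q^{-B_q},\qquad B_q\to\infty.\notag
\end{align}
Since $Q$ is irrational, we can take $q\to\infty$. After decreasing $B_q$ we may assume that $B_q\le\log q$. Put
\begin{align}
T=q^{B_q/3},\qquad\ell_x=Q_q(x)=x_1^2+\frac{r_1}qx_1x_2+\frac{r_2}qx_2^2.\notag
\end{align}
Then $\ell_x=Q(x)(1+O(T^{-3}))$, $q=T^{o(1)}$ and $\LL\le(\log q)^2$. Distinct values of $Q_q$ differ by at least $1/q$, so (R2) holds. Let
\begin{align}
M=\begin{pmatrix}2q&r_1\\r_1&2r_2\end{pmatrix},\qquad\Delta=\det M\asymp q^2.\notag
\end{align}
We have $|Mx|\asymp q|x|$ and
\begin{align}
\label{bil}
2q\big(Q_q(x)-Q_q(y)\big)=u^tMv.
\end{align}
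For a primitive $e\in\ZZ^2$, let $d(e)$ be the greatest common divisor of the entries of $Me$. It divides $\Delta$. Let $e^\perp$ be a primitive vector with $e^tMe^\perp=0$, so that
\begin{align}
\label{perp}
|e^\perp|=|Me|/d(e)\asymp q|e|/d(e).
\end{align}

\smallskip
\emph{Proof of (R1).} Since the $\ell_x$ are bounded below, we may assume $X\gg1$. The pairs with $x=\pm y$ contribute $c_0X+O(X^{1/2})$ to $R(X)$, where $c_0\asymp1$. By \eqref{bil}, every other pair has $u=je$ and $v=j'e^\perp$ with $jj'\neq0$, for a primitive $e$ that is unique up to sign. The conditions on the integers $j,j'$ are
\begin{align}
je\equiv j'e^\perp\pmod2,\qquad j^2Q_q(e)+j'^2Q_q(e^\perp)\le4X.\notag
\end{align}
For a certain $c_e\asymp(|e||e^\perp|)^{-1}$, the number of such $(j,j')$ is $c_eX+O(X^{1/2})$. Because $jj'\neq0$, it is also $O(c_eX)$, and it is zero unless $|e|\ll X^{1/2}\le T$.

The entries of $M$ have greatest common divisor at most $2$. So, for $d\mid\Delta$, the solutions of $Me\equiv0\pmod d$ form a lattice of index at least $d/2$. This lattice contains $O(1+Y^2/d)$ primitive vectors of length at most $Y$. Summing over dyadic ranges of $|e|$ and using \eqref{perp}, we find
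\begin{align}
\sum_{q<|e|\ll T}c_e\ll\sum_{d\mid\Delta}\frac dq\Big(\frac1{q^2}+\frac{\LL}d\Big)\ll\frac{\LL}q\sum_{d\mid\Delta}1=o(1).\notag
\end{align}
Put $c_T=c_0+\sum_{|e|\le q}c_e$, with $e$ taken up to sign. For $X\le T^2$ we have shown that $R(X)\ll c_TX$ and
\begin{align}
R(X)=c_TX+O(q^2X^{1/2})+o(X).\notag
\end{align}
Since $q=T^{o(1)}$, this proves (R1).

\smallskip
\emph{Proof of (R3).} Let $J$ be the rotation through a right angle, and put $w=JMv$, so that $|u^tMv|=|\det(u,w)|$. The vector $w$ runs over the lattice $\Omega=JM\ZZ^2$, which contains $\Delta\ZZ^2$. Let $\mathcal N(Y,\theta)$ be the number of $(u,w)\in\ZZ^2\times\Omega$ with
\begin{align}
0<\det(u,w)\le2q,\qquad\theta^{-2}|u|^2+\theta^2|w|^2\le Y^2.\notag
\end{align}
By (R1), \eqref{bil} and the symmetry $w\mapsto-w$, it is enough to prove that
\begin{align}
\label{goal}
\mathcal N(Y,q^{-1/2})\ll X\qquad\text{when }Y^2\asymp qX,\quad X\ge T^{1/2}.
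\end{align}

The count is elementary for $\theta=1/q$. In that case $|u|\le Y/q$ and $|v|\ll Y$. Fix $u=je$ with $j\ge1$ and $e$ primitive. The determinant is a multiple of $jd(e)$, so it has at most $2q/(jd(e))$ possible values. For each value, $v$ lies in one coset of $\ZZ e^\perp$. As $|e^\perp|\ll Y$, this leaves $O(Y/|e^\perp|)$ choices of $v$. By \eqref{perp}, for every $Y$,
\begin{align}
\label{skew}
\mathcal N(Y,1/q)\ll\sum_{0<|u|\le Y/q}\frac Y{|u|}\ll\frac{Y^2}q.
\end{align}

We pass from one value of $\theta$ to the other by using the spectral gap of the principal congruence subgroup $\Gamma=\Gamma(\Delta)$. For $z\in\HH$, let $n(r,z)$ be the number of $\gamma\in\Gamma$ with $\dist(i,\gamma z)\le r$ in the hyperbolic metric. We claim that if $z$ and $z'$ lie within $O(\log q)$ of $i$, then
\begin{align}
\label{compare}
n(r,z)\le n(r+4,z')+O\big(q^{O(1)}\exp(3r/4)\big)\qquad(r\ge0).
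\end{align}

Let $\psi_z$ be the function on $\Gamma\backslash\HH$ obtained by summing the indicator function of the unit disc about $z$ over $\Gamma$. Its integral is the area $a$ of that disc. Since $\Gamma\subset SL_2(\ZZ)$, we have $\psi_z\le q^{O(1)}$. Let $\mathcal A_r$ be the operator of integration over discs of radius $r$. Unfolding gives
\begin{align}
a^2n(r,z)\le(\mathcal A_{r+2}\psi_z,\psi_i)\le a^2n(r+4,z).\notag
\end{align}
By Selberg's theorem \cite{Sel}, the spectrum of the Laplacian on the orthogonal complement of the constants in $L^2(\Gamma\backslash\HH)$ lies in $[3/16,\infty)$. The spherical functions for this range are $O(\exp(-r/4))$ at distance $r$. So $\mathcal A_{r+2}$ has norm $O(\exp(3r/4))$ on that complement, which contains $\psi_z-\psi_{z'}$. This proves \eqref{compare}.

The matrices with columns $u\in\ZZ^2$, $w\in\Omega$ and determinant in $[1,2q]$ are permuted freely by left multiplication by $\Gamma$. By the Hermite normal form they fall into $q^{O(1)}$ orbits. Since the cosets of $\Gamma$ in $SL_2(\ZZ)$ have representatives of size $\Delta^{O(1)}$, each orbit has a representative $G$ with entries of size $q^{O(1)}$.

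For a real matrix $g$ of positive determinant, the sum of the squares of the entries is $2\det g\,\cosh\dist(i,gi)$. So the orbit of $G$ contributes $n(r,z_\theta)$ to $\mathcal N(Y,\theta)$, where
\begin{align}
2\det G\,\cosh r=Y^2,\qquad z_\theta=G\begin{pmatrix}\theta^{-1}&0\\0&\theta\end{pmatrix}i.\notag
\end{align}
For both values of $\theta$, the point $z_\theta$ lies within $O(\log q)$ of $i$. Also $\exp(r)\le Y^2$ and $\cosh(r+4)\le64\cosh r$. Summing \eqref{compare} over the orbits and using \eqref{skew}, we obtain
\begin{align}
\mathcal N(Y,q^{-1/2})\le\mathcal N(8Y,1/q)+O\big(q^{O(1)}Y^{3/2}\big)\ll X+q^{O(1)}X^{3/4}\ll X.\notag
\end{align}
This is \eqref{goal}.
\end{proof}

\section{completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemmas \ref{lemdio} and \ref{lemliou}, Proposition \ref{prop} applies to $\zeta_Q$ for an unbounded set of $T$, and for all large $T$ if $Q$ is Diophantine. By \eqref{abs} we have $|S(t)|^2\ll T^{8/25}$. So \eqref{mass} gives $|\mathcal E|\gg T^{17/25}\LL$, and \eqref{main1} follows from \eqref{count}.
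\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $\mu=(k-1)/2$, $\ell_n=\lambda_n=n+\kappa$ and $a_n=b_n\lambda_n^{-\mu}$. After multiplying $f$ by a constant of modulus one we may assume that $\varepsilon_f=1$. Taking the Mellin transform of $f(iy/H)$ and using (b), we obtain \eqref{fe} with $A=H/2\pi$.

Long closed horocycles become equidistributed on a hyperbolic surface of finite area \cite{Sar}. By (a), it follows that
\begin{align}
y^k\sum_n|b_n|^2e^{-4\pi\lambda_ny}=\int_0^1y^k|f(x+iy)|^2dx\notag
\end{align}
tends to a positive limit as $y\to0$. Karamata's Tauberian theorem and partial summation give $\sum_{\lambda_n\le X}|a_n|^2\sim cX$ with $c>0$. Since the $\lambda_n$ are spaced by $1$, this implies \eqref{abs} and (R1)--(R3) for all large $T$. So Proposition \ref{prop} applies.

Put $N=T^{8/25}$, so that $N^2/T=N^{-9/8}$. In what follows all indices satisfy $1<\lambda_n\le N$. Let $\mathcal M$ be the maximum, over $(n_1,n_2)$, of the number of $(n_3,n_4)$ with
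\begin{align}
\label{near}
|\lambda_{n_1}\lambda_{n_2}-\lambda_{n_3}\lambda_{n_4}|\le N^{-9/8}.
\end{align}
Choose an integrable $\Phi_1\ge\mathbf 1_{[0,3]}$ whose Fourier transform is supported in $[-1,1]$. When we expand $\int\Phi_1(t/T)|S(t)|^4dt$, only quadruples satisfying \eqref{near} survive. By the inequality of the arithmetic and geometric means,
\begin{align}
\int_0^{3T}|S(t)|^4dt\ll T\mathcal M\Big(\sum_{\lambda_n\le N}\frac{|a_n|^2}{\lambda_n}\Big)^2\ll T\mathcal M\LL^2.\notag
\end{align}
Cauchy's inequality, \eqref{mass} and \eqref{count} now give
\begin{align}
\label{last}
N_s(T,L(\cdot,f))\gg T\LL/\mathcal M.
\end{align}

The left side of \eqref{near} is $|u+v\kappa|$, where $u=n_1n_2-n_3n_4$ and $v=n_1+n_2-n_3-n_4$. Here $|v|\le2N$. Suppose first that
\begin{align}
\label{sep}
\|v\kappa\|>N^{-9/8}\qquad\text{for }1\le v\le2N.
\end{align}
Then \eqref{near} forces $u=v=0$, so $\{n_3,n_4\}=\{n_1,n_2\}$ and $\mathcal M\le2$. In this case \eqref{last} gives \eqref{main2}.

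If $\kappa$ is an algebraic irrational, Roth's theorem \cite{Roth} gives $\|v\kappa\|\gg v^{-17/16}$, so \eqref{sep} holds for all large $T$. If $\kappa$ is any irrational and $q$ is the denominator of a convergent to $\kappa$, then $\|v\kappa\|>1/(2q)$ for $1\le v<q$. So \eqref{sep} holds for $N=q/3$ when $q$ is large.

Finally, suppose that \eqref{sep} fails, say $|u_0+v_0\kappa|\le N^{-9/8}$ with $1\le v_0\le2N$. Every solution of \eqref{near} then has $|uv_0-u_0v|\le4N^{-1/8}<1$. Hence $uv_0=u_0v$, which is the same as
\begin{align}
(v_0n_3-u_0)(v_0n_4-u_0)=(v_0n_1-u_0)(v_0n_2-u_0).\notag
\end{align}
The right side is a positive integer of size $O(N^4)$. By the divisor bound, $\mathcal M\ll T^\epsilon$. So \eqref{last} gives $N_s(T,L(\cdot,f))\gg T^{1-\epsilon}$ in all cases.
\end{proof}

{\bf Remark.} Theorem \ref{thm1} does not give a positive proportion of simple zeros. By Proposition \ref{prop}, that would follow from the bound $\int_0^{3T}|S(t)|^4dt\ll T\LL^2$, which we have not proved for $\zeta_Q$. The argument also does not apply to rational forms. For them $R(X)$ has order $X\log X$, so (R1) fails.

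\end{document}
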